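\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newtheorem*{conventions}{Conventions}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\R{\mathbf R}
\newcommand\Aff{\mathbf A}
\newcommand\Sch{\mathbf S}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Hilb{Hilb}

\title{Hilbert schemes of points and multisets}
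\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend to every characteristic the derived McKay correspondence of
Bridgeland, King, Reid and Haiman for the Hilbert scheme of $n$ points on a
smooth surface. For the affine plane we prove it over the integers. In
characteristic $p\le n$ the usual formulation is false, and the correct one is
obtained by replacing representations of the symmetric group with Hecke-Mackey
functors on multisets. We also deduce that Haiman's $n!$ theorem holds over
every field.
\end{abstract}

Over the complex numbers, theorems of Haiman and of Bridgeland, King and Reid
(cf.\ \cite{H1,H2,BKR}) identify the derived category of the Hilbert scheme of
$n$ points in the plane with that of $\Sigma_n$-equivariant coherent sheaves on
$(\Aff^2)^n$. The equivalence is given by a vector bundle of rank $n!$, the
Procesi bundle, and it persists in large characteristic (cf.\ \cite{BK,BFG}).
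In characteristic $p\le n$ there can be no such equivalence: the Hilbert scheme
is still smooth, while equivariant sheaves have $\Ext$-groups in arbitrarily
high degrees. This leaves the problem of what the correspondence should be when
the group order is not invertible (cf.\ \cite{Ya} for the problems of the wild
McKay correspondence in general), and of whether the Procesi bundle exists at
all. In this article we solve both.

The form of the answer comes from Ekedahl and Salomonsson \cite{ES}. They
showed that Macdonald's description of polynomial functors by representations
of symmetric groups becomes valid over any ring once sets are replaced by
multisets, and representations by Hecke-Mackey functors. We make the same
replacement on the Hilbert scheme. A multiset $\alpha$ of cardinality $n$
determines a product of symmetric powers of the plane, and normalising the
Hilbert scheme in the function field of that product gives a sheaf
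$\cP_\alpha$. We prove that, already over $\Z$, these sheaves are vector
bundles, have no higher extensions between them and generate the derived
category. The morphisms between them form the category of multisets of
\cite{ES} with polynomial coefficients. In terms of algebras this gives, for
every Noetherian commutative ring $k$, an equivalence
\[
D^b\bigl(\operatorname{coh}\Hilb^n(\Aff^2_k)\bigr)\simeq
D^b\bigl(\operatorname{mod}\Gamma^n(M_n(k[x,y]))\bigr)
\]
(Theorem \ref{main}), with a counterpart for any smooth surface (Corollary
\ref{surfaces}). When $n!$ is invertible ordinary sets suffice and the classical
statement results. In the last section we show that over any field the
isospectral Hilbert scheme is normal and Gorenstein and the Garsia--Haiman
modules have dimension $n!$. For $p\le n$ the only earlier tilting bundle of
this kind that we know of is for $n=2$, where the fibres of the Hilbert--Chow
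morphism have dimension at most one and Van den Bergh's construction \cite{VdB}
applies.

The theorem in characteristic zero is an input to our proof. We also follow
Haiman in combining induction on $n$ with flatness over the $y$-coordinates. His
proof of flatness extracts a direct summand by averaging over a group, which is
not available to us. We construct bases instead, by moving a multiset around a
circle and applying a transfer whenever points collide. The construction is
modelled on the pavings of affine Springer fibres \cite{GKM}, whose relation
with Haiman's ideals is due to Kivinen \cite{Ki}, and on Webster's straight-line
bases for Coulomb branches \cite{We}, but uses none of their results. Flatness
gives depth equal to half the dimension, which over a field just fails to
suffice for a duality argument. Over $\Z$ the prime $p$ supplies one more unit
of depth, and that is enough. The final step, deducing generation from the
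triviality of the canonical bundle, is as in \cite{BKR,BK}.

\begin{conventions}
Schemes and tensor products are over $\Z$ unless the context says otherwise, and
a subscript $k$ denotes extension of scalars to $k$. We put $A=\Z[x,y]$ and
$A_n=A^{\otimes n}=\Z[x_1,y_1,\dots,x_n,y_n]$, with fraction field $K$. We put
$R=A_n^{\Sigma_n}$, and $R_x,R_y\subset R$ are the rings of symmetric
polynomials in the $x_i$ resp.\ the $y_i$. We write $\mathbf y$ for
$y_1,\dots,y_n$, similarly for other letters, and $\Delta=\prod_{i<j}(y_j-y_i)$.
\end{conventions}

\section{Preliminaries}

\subsection{Multisets}

We recall what we need from \cite[\S1]{ES}. A finite \emph{multiset} is a finite
set whose elements carry positive multiplicities, and its \emph{cardinality} is
their sum. A \emph{multijection} $f\colon\alpha\to\beta$ is a map for which the
multiplicity of each element of $\beta$ is the total multiplicity of its fibre.
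We write $[1^n]$ for the ordinary set $\{1,\dots,n\}$ and $[n]$ for one element
of multiplicity $n$.

If $\alpha$ has cardinality $n$, the multijections $[1^n]\to\alpha$ form a
transitive $\Sigma_n$-set $\Sigma^\alpha$. We fix one of them, call its fibres
the \emph{blocks} of $\alpha$ and denote its stabiliser by $\Sigma_\alpha$. The
orbits on $\Sigma^\alpha\times\Sigma^\beta$ are the $\Sigma^\gamma$, where
$\gamma$ runs over the \emph{bimultijections}: the multisets supported in
$\alpha\times\beta$ for which both projections are multijections.

For a module or sheaf $M$ with an action of $\Sigma_n$ we put
\[
M_\alpha:=\Hom_{\Sigma_n}(\Z[\Sigma^\alpha],M)\cong M^{\Sigma_\alpha}.
\]
A multijection $f\colon\alpha\to\beta$ gives an inclusion
$f^*\colon M_\beta\to M_\alpha$ and a transfer $f_*\colon M_\alpha\to M_\beta$.
They satisfy the Mackey formula and $f_*f^*=\deg f$, where
$\deg f=|\Sigma_\beta|/|\Sigma_\alpha|$. In other words
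$\alpha\mapsto M_\alpha$ is a \emph{Hecke-Mackey functor}. With $V=\Z^n$ we have
$(M\otimes V^{\otimes n})^{\Sigma_n}=\bigoplus_\alpha M_\alpha$, where $\alpha$
runs over the multisets of cardinality $n$ supported in $\{1,\dots,n\}$.

\subsection{Divided power functors}

For a free $\Z$-module $N$ we have $\Gamma^n(N)=(N^{\otimes n})^{\Sigma_n}$,
and $\Gamma^\alpha(N)=(N^{\otimes n})_\alpha$ is the tensor product of the
divided powers given by the multiplicities of $\alpha$. The corresponding
product of exterior powers is denoted $\Lambda^\alpha(N)$.

\begin{definition}
We let $\Sch$ be the $R$-algebra
\[
\Sch:=\Gamma^n(M_n(A))=\bigl(A_n\otimes\End(V^{\otimes n})\bigr)^{\Sigma_n}.
\]
\end{definition}

It is one of the generalised Schur algebras of \cite{EK}. It is finite over
$R$, free over $\Z$, and isomorphic to its opposite by transposition.
Decomposing into orbits gives
\[
\Sch=\bigoplus_{\alpha,\beta}\ 
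\bigoplus_{\alpha\xleftarrow{g}\gamma\xrightarrow{f}\beta}\Gamma^\gamma(A),
\]
the inner sum running over bimultijections. If $M$ is a $\Sigma_n$-equivariant
$A_n$-module, then $\Sch$ acts on $\bigoplus M_\alpha$, with
$a\in\Gamma^\gamma(A)$ acting as $f_*\,a\,g^*$. Thus $\Sch$ is the algebra of a
category whose objects are multisets. With $\Z$ in place of $A$ this is the
category whose modules are the Hecke-Mackey functors, or equivalently the strict
polynomial functors, of degree $n$ (cf.\ \cite[\S3]{ES}).

We shall use the Weyl functors $W_\lambda$, for $\lambda$ a partition of $n$.
They are strict polynomial functors over $\Z$ taking free modules to free
modules, and have the following properties.
\begin{itemize}
\item The bifunctor $\Gamma^n(N\otimes N')$ has a finite filtration with
quotients $W_\lambda(N)\otimes W_\lambda(N')$ (the dual of
\cite[Thm.~III.1.4]{ABW}).
\item $W_\lambda$ has a finite left resolution by summands of finite sums of the
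$\Gamma^\alpha$, and a finite right resolution by summands of finite sums of the
$\Lambda^\alpha$ (cf.\ \cite{AB}; the second is dual to the resolution of a
Schur functor).
\end{itemize}
These functors extend to free modules of infinite rank by direct limits. If $N$
is a module over a ring $E$, both free over $\Z$, then the value on $N$ of a
strict polynomial functor of degree $n$ is naturally a $\Gamma^n(E)$-module.

\begin{proposition}\label{algebra}
(i) $R$ is Cohen--Macaulay and $\Sch$ is a maximal Cohen--Macaulay $R$-module.

(ii) $\Sch$ has a finite resolution by projective $\Sch$-bimodules, and has
finite global dimension.
\end{proposition}
\begin{proof}
The module $\Lambda^\beta(\Z[x])$ is free of rank one over
$\Gamma^\beta(\Z[x])$, which is finite and free over $R_x$. As
$\Lambda^\alpha(\Z[x]^n)$ is a finite sum of such modules, the right resolution
shows that $W_\lambda(\Z[x]^n)$ is a finite projective $R_x$-module. The
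filtration of $\Sch=\Gamma^n(\Z[x]^n\otimes\Z[y]^n)$ then shows that $\Sch$ is
finite and projective over the polynomial ring $R_x\otimes R_y$. So is its
direct summand $R$, and (i) follows.

For (ii) let $N$ and $N'$ be the modules of columns resp.\ rows over $M_n(A)$.
The Koszul complex on $x\otimes1-1\otimes x$ and $y\otimes1-1\otimes y$ is a
resolution of bimodules
\[
0\to N\otimes N'\to(N\otimes N')^2\to N\otimes N'\to M_n(A)\to0.
\]
Let $L_\bullet\to M_n(A)$ be the associated simplicial resolution. It is a
homotopy equivalence of simplicial abelian groups, so $\Gamma^n(L_\bullet)$ is a
resolution of $\Sch$ by bimodules. Its normalised complex vanishes above degree
$2n$ (cf.\ \cite[4.23]{DP}), and its terms are summands of bimodules
$\Gamma^n(N^r\otimes N')$. By the filtration and the left resolutions, these
have finite resolutions by summands of sums of bimodules
$\Gamma^\alpha(N^r)\otimes\Gamma^\beta(N')$. Now $\Gamma^\alpha(N^r)$ is a sum
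of modules $\Gamma^\gamma(N)$, each of which is a summand of
$\Gamma^n(N^n)=\Sch$, and similarly on the right. This gives the first claim.

Tensoring the bimodule resolution with an $\Sch$-module that is free over $\Z$
gives a projective resolution of that module, of the same length. The first
syzygy of any module is free over $\Z$, so the global dimension is finite.
\end{proof}

\begin{remark}
That $R$ is Cohen--Macaulay is known by combinatorial methods (cf.\
\cite{GS,BM}).
\end{remark}

\subsection{Hilbert schemes}

Put $H=H_n=\Hilb^n(\Aff^2)$ and $X=X_n=\Spec R$. We shall use the following
standard facts.
\begin{itemize}
\item $H$ is smooth over $\Z$ with geometrically irreducible fibres of dimension
$2n$ (cf.\ \cite{Fo}).
\item The Hilbert--Chow morphism $\pi\colon H\to X$ is projective. It identifies
the open set $H^\circ$ of \'etale subschemes with the quotient of the space of
$n$ distinct ordered points by its free $\Sigma_n$-action. If $\cB$ is the
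tautological quotient of $A\otimes\cO_H$, of rank $n$, then $\cO(1):=\det\cB$ is
ample (cf.\ \cite{ESk}).
\item The geometric fibre of $\pi$ over a cycle supported on $l$ points has
dimension $n-l$ (cf.\ \cite{Pr} for arbitrary characteristic).
\end{itemize}

Let $D$ be the divisor of the section $1\wedge y\wedge\dots\wedge y^{n-1}$ of
$\cO(1)$, and let $U$ be its complement. On the space of distinct ordered points
$D$ pulls back to the divisor of $\Delta$. The points of $U$ are the ideals
generated by a monic polynomial of degree $n$ in $y$ and an element
$x-\sum_{l<n}c_ly^l$. Hence $U=\Spec\Z[\mathbf c,\mathbf y]^{\Sigma_n}$, where
the $\Sigma_n$-invariant elements $c_0,\dots,c_{n-1}$ of $K$ are determined by
\begin{equation}\label{interpolation}
x_i=\sum_{l<n}c_ly_i^l,\qquad i=1,\dots,n.
\end{equation}

\begin{lemma}\label{geometry}
(i) The complement of $U\cup H^\circ$ has codimension at least two in every
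fibre of $H\to\Spec\Z$.

(ii) There is a canonical module $\omega$ of $R$ such that, for all
$\cF,\cG\in D^b(\operatorname{coh}H)$,
\[
\RHom_R(\RHom(\cF,\cG),\omega)\cong\RHom(\cG,\cF).
\]
\end{lemma}
\begin{proof}
In a geometric fibre the subschemes supported on $l$ points form a locus of
dimension $n+l$. For $l=n-1$ this locus is irreducible and meets $U$, which
gives (i).

The invariant form $\bigwedge_i(dx_i\wedge dy_i)$ generates $\omega_{H/\Z}$ on
$H^\circ$. By (\ref{interpolation}) it equals
$\pm\Delta\,d\mathbf c\wedge d\mathbf y=\pm d\mathbf c\wedge d\mathbf e$, where
$\mathbf e$ denotes the elementary symmetric functions of $\mathbf y$. So it
generates on $U$ too, and $\omega_{H/\Z}$ is trivial by (i). As $H$ is regular
and $R$ is Cohen--Macaulay, (ii) is now Grothendieck duality for $\pi$.
\end{proof}

\section{Procesi sheaves}

The function field of $H$ is $K^{\Sigma_n}$.

\begin{definition}
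Let $\cQ$ be the integral closure of $\cO_H$ in $K$. The \emph{Procesi sheaf} of
a multiset $\alpha$ of cardinality $n$ is $\cP_\alpha:=\cQ_\alpha$. We put
$\cP:=(\cQ\otimes V^{\otimes n})^{\Sigma_n}=\bigoplus_\alpha\cP_\alpha$.
\end{definition}

Thus $\cP_\alpha$ is the integral closure of $\cO_H$ in $K^{\Sigma_\alpha}$. It
is coherent and reflexive of rank $n!/|\Sigma_\alpha|$, and $\cP_{[n]}=\cO_H$
and $\cP_{[1^n]}=\cQ$. Its spectrum is \'etale over $H^\circ$, and its sections
over $U$ form the polynomial ring $\Z[\mathbf c,\mathbf y]^{\Sigma_\alpha}$.

Over $\mathbf C$, Haiman \cite{H1} proved that the reduced fibre product of $H$
and $(\Aff^2)^n$ over $X$ is normal and Cohen--Macaulay. Hence it is the
spectrum of $\cQ_{\mathbf C}$, which is locally free. By \cite{BKR} and
\cite{H2}, $R\Gamma(\cQ_{\mathbf C}\otimes-)$ is then an equivalence onto the
derived category of $A_{n,\mathbf C}\rtimes\Sigma_n$. Its inverse takes the free
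module of rank one to the dual of $\cQ_{\mathbf C}$, so $\cQ_{\mathbf C}$ has no
higher self-extensions. In characteristic zero each $\cP_\alpha$ is a summand of
$\cQ$, and therefore
\begin{equation}\label{zero}
\cP_\Q\text{ is locally free and }\Ext^j(\cP_\Q,\cP_\Q)=0\text{ for }j>0.
\end{equation}

To describe sections we let $H'\subset H$ be the open set where $x_1\cdots x_n$
is invertible, and put
\[
C:=\Z[\mathbf c,\mathbf y,(x_1\cdots x_n)^{-1}]\subset
\Z[\mathbf y,\Delta^{-1}][\mathbf x^{\pm1}].
\]
For $f$ in the larger ring, $o_{ij}(f)\ge0$ will denote the largest order of a
pole along $y_i=y_j$ among the coefficients of $f$ as a Laurent polynomial in
$\mathbf x$. We let $M_\alpha(d,d')$ be the $R_y$-module of those
$f\in C^{\Sigma_\alpha}$ for which $o_{ij}(f)\le d$ when $i$ and $j$ are in the
same block of $\alpha$, and $o_{ij}(f)\le d'$ when they are not. The dual of a
sheaf $\cF$ is denoted $\cF^*$.

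\begin{proposition}\label{sections}
(i) $\End(\cP)=\Sch$.

(ii) For $d\ge1$ there are isomorphisms of $R_y$-modules
\[
\Gamma(H',\cP_\alpha(d))\cong M_\alpha(d,d),\qquad
\Gamma(H',\cP_\alpha^*(d))\cong M_\alpha(d,d-1).
\]
\end{proposition}
\begin{proof}
As $A_n$ is integral over $R$, the sheaf $\cQ$ is an equivariant $A_n$-module,
so $\Sch$ acts on $\cP$. By \'etale descent the endomorphisms of $\cP$ over
$H^\circ$ are the equivariant endomorphisms of $\cO\otimes V^{\otimes n}$ on the
space of distinct ordered points. The complement of that space in $(\Aff^2)^n$
has codimension two, so these endomorphisms form exactly $\Sch$. Restriction to
$H^\circ$ is injective, and (i) follows.

By reflexivity and Lemma \ref{geometry}, sections may be computed on
$U\cup H^\circ$. For $f\in K^{\Sigma_\alpha}$ to be a section of
$\cP_\alpha(dD)$ over $H'$, the condition on $U$ is that $f\in C$, and the
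condition on $H^\circ$ is that $\Delta^df\in\Z[\mathbf x^{\pm1},\mathbf y]$. This
gives the first isomorphism.

The trace form identifies $\cP_\alpha^*$ with the inverse different. The
different is trivial on $H^\circ$. On $U$ it is generated by the Jacobian of
multiplication of monic polynomials, which is the product $\Delta_\alpha$ of the
$y_i-y_j$ over the unordered pairs in different blocks. Multiplication by
$\Delta_\alpha$ gives the second isomorphism.
\end{proof}

For $n=a+b$ with $a,b>0$, let $\Omega\subset X_a\times X_b$ be the open set of
pairs of cycles with disjoint supports. Addition of cycles is an \'etale map
$\Omega\to X$, and disjoint union identifies $(H_a\times H_b)|_\Omega$ with
$H\times_X\Omega$. The images of these maps cover the complement of the
\emph{small diagonal}, the locus of cycles supported on one point.

\begin{proposition}\label{factorisation}
Assume that the Procesi sheaves on $H_a$ and $H_b$ are locally free. Then the
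pullback of $\cP_\alpha$ to $(H_a\times H_b)|_\Omega$ is
$\bigoplus\cP_\beta\boxtimes\cP_\gamma$, the sum running over the decompositions
$\alpha=\beta+\gamma$ with $\beta$ of cardinality $a$.
\end{proposition}
\begin{proof}
These decompositions index the orbits of $\Sigma_a\times\Sigma_b$ on
$\Sigma^\alpha$, so the two sheaves of algebras agree at the generic point. The
first is integrally closed, as normalisation commutes with \'etale base change.
The spectrum of the second is Cohen--Macaulay by assumption, and is smooth over
$\Z$ outside codimension two by Lemma \ref{geometry}. Hence it is normal as
well.
\end{proof}

\section{Flatness}

Our aim in this section is to show that $M:=M_\alpha(d,d')$ is free over $R_y$
when $d\ge1$ and $d'\in\{d,d-1\}$. We write $d_{ij}$ for $d$ or $d'$ according as
$i$ and $j$ are in the same block or not.

It is convenient to allow real exponents. We work in the group ring of $\R^n$
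over $\Z[\mathbf y,\Delta^{-1}]$, with basis $x^\zeta$, $\zeta\in\R^n$. The
action of $\Sigma_n$ and the pole orders $o_{ij}$ extend to this ring. We write
$s_{ij}$ for a transposition and $|\zeta|$ for Euclidean length.

Choose $\eta\in\Q^n$ with $\eta_i=\eta_j$ when $i$ and $j$ are in the same
block, and $\eta_i-\eta_j\notin\Z$ otherwise. This places the multiset $\alpha$
on the circle $\R/\Z$. We shall filter $x^\eta M$ by the length of exponents.
For $\xi\in\eta+\Z^n$ let $\Sigma_\xi\subset\Sigma_\alpha$ be its stabiliser, and
define the $\Sigma_\xi$-invariant polynomial
\[
\Pi_\xi:=\prod_{\xi_i>\xi_j}
(y_i-y_j)^{\min(d_{ij},\lfloor\xi_i-\xi_j\rfloor)}.
\]

\begin{lemma}\label{upper}
If all exponents of $F\in x^\eta M$ have length at most $|\xi|$, then the
coefficient of $x^\xi$ in $F$ lies in $\Pi_\xi^{-1}\Z[\mathbf y]^{\Sigma_\xi}$.
\end{lemma}
\begin{proof}
The coefficient is $\Sigma_\xi$-invariant, and its pole along $y_i=y_j$ has order
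at most $d_{ij}$. It remains to bound that order by $\lfloor\delta\rfloor$ when
$\delta:=\xi_i-\xi_j\ge0$.

Put $u=y_i-y_j$ and $w=(x_i-x_j)/u$, and let $O$ be the localisation of
$\Z[\mathbf y]$ at $(u)$. In (\ref{interpolation}) replace the $j$'th equation
by the difference of the $i$'th and the $j$'th, divided by $u$. The new system
has determinant $\pm\Delta/u$, a unit of $O$, so
$C\subset O[\mathbf x^{\pm1},w]$. Write an element of the latter ring as
$\sum_{a\le m}g_aw^a$ with $g_a\in O[\mathbf x^{\pm1}]$ and $m$ minimal. If
$m>0$, then $u$ does not divide $g_m$. In that case the pole has order exactly
$m$, and its leading coefficient is a non-zero Laurent polynomial divisible by
$(x_i-x_j)^m$.

Let $v$ be the exponent of $x_i/x_j$. The ring $O[\mathbf x^{\pm1},w]$ is graded
by $\Z^n/\Z v$, so the above applies to $x^{-\eta}$ times the part of $F$ with
exponents in $\xi+\Z v$. Now $|\xi-av|\le|\xi|$ only for $0\le a\le\delta$. That
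part is therefore a monomial times a polynomial of degree at most
$\lfloor\delta\rfloor$ in $x_j/x_i$, which forces $m\le\lfloor\delta\rfloor$.
\end{proof}

To show that all such coefficients occur we shall move from $0$ to $\xi$ along a
straight line. The following conditions keep track of the poles on the way.

\begin{definition}
Let $I\subset\R$ be a set with $N$ elements. An element $F$ is
\emph{$I$-bounded at $(i,j)$} if $o_{ij}(F)\le\lceil N/2\rceil$ and, when $N$ is
odd and $r$ is the middle element of $I$, also
\[
o_{ij}\bigl(F-(x_i/x_j)^rs_{ij}F\bigr)\le\lfloor N/2\rfloor.
\]
For $\theta\in\R^n$ and $b>0$ we let $L(\theta,b)$ be the group of those
$F\in x^\theta C$ which, for all $i\ne j$, are $I_{ij}$-bounded at $(i,j)$ for
$I_{ij}=(\theta_i-\theta_j+\Z)\cap(-b,b)$.
\end{definition}

The conditions at $(i,j)$ and $(j,i)$ coincide, and $L(\theta,b)$ depends on
$\theta$ only modulo $\Z^n$.

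\begin{lemma}\label{moves}
In (i) and (ii) let $F$ be $I$-bounded, all bounds being at a fixed pair
$(i,j)$.

(i) If $h\in\Z[\mathbf y,\Delta^{-1}]$ has no pole along $y_i=y_j$, then $hF$ is
$I$-bounded. For $\tau\in\R^n$ the element $x^\tau F$ is
$(I+\tau_i-\tau_j)$-bounded.

(ii) $F$ is $J$-bounded whenever $|J|>|I|$, and $(y_i-y_j)F$ is $J$-bounded
whenever $|J|\ge|I|-1$.

(iii) If $\theta_i-\theta_j\in\Z$, then the divided difference
$\partial_{ij}=(y_i-y_j)^{-1}(1-s_{ij})$ preserves $L(\theta,b)$.
\end{lemma}
\begin{proof}
The first claim of (i) holds as $h-s_{ij}h$ vanishes along $y_i=y_j$, and the
second as $(x_i/x_j)^{\tau_i-\tau_j}s_{ij}(x^\tau)=x^\tau$. For (ii), any
element with $o_{ij}\le\lfloor|J|/2\rfloor$ is $J$-bounded, and this inequality
holds in both cases.

In (iii) we may assume that $\theta_i=\theta_j$. The operator $\partial_{ij}$
preserves $\Z[\mathbf y]$ and is linear over the $s_{ij}$-invariants, so it
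preserves $x^\theta C$. Let $F\in L(\theta,b)$. As $s_{ij}$ permutes the defining
conditions, $F-s_{ij}F\in L(\theta,b)$. By (i), $\partial_{ij}F$ then satisfies
the conditions at all pairs other than $\{i,j\}$. At that pair the set
$I_{ij}=\Z\cap(-b,b)$ has an odd number $2m-1$ of elements, with middle element
$0$. Hence $o_{ij}(F-s_{ij}F)\le m-1$ and $o_{ij}(\partial_{ij}F)\le m$. The
remaining condition holds as $\partial_{ij}F$ is $s_{ij}$-invariant.
\end{proof}

\begin{lemma}\label{lower}
Let $\xi\in\eta+\Z^n$ and $g\in\Z[\mathbf y]^{\Sigma_\xi}$. There is an
$F\in x^\eta M$ in which $x^\xi$ has coefficient $g/\Pi_\xi$, and whose exponents
outside the orbit $\Sigma_\alpha\xi$ are all shorter than $\xi$.
\end{lemma}
\begin{proof}
Choose an irrational $\epsilon$ with $0<\epsilon<1$, smaller than the distance
from $\eta_i-\eta_j$ to $\Z$ whenever $i$ and $j$ are in different blocks. Put
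$\kappa=d-\epsilon$ if $d'=d$, and $\kappa=d-1+\epsilon$ if $d'=d-1$.

We shall follow the groups $L(t\xi,t\kappa)$ for $0<t\le1$. Order each pair so
that $\delta=\delta_{ij}:=\xi_i-\xi_j\ge0$. At time $t$ we have
\begin{equation}\label{window}
I_{ij}=\{\,t\delta-a : a\in\Z,\ t(\delta-\kappa)<a<t(\delta+\kappa)\,\}.
\end{equation}
Call $t$ a \emph{crossing} if some $t(\delta\pm\kappa)$ is an integer. Call it a
\emph{collision} if some $t\delta$ is a positive integer, or if $t=1$. There are
finitely many of each. Crossings are irrational and collisions rational, so no
time is both. We carry along a $\Sigma_\xi$-invariant element $F$ of
$L(t\xi,t\kappa)$. For small $t$ it is $gx^{t\xi}$, which has no poles, and it
changes by three rules.

\emph{Between special times.} When $t$ increases by $\tau$ we multiply $F$ by
$x^{\tau\xi}$. The integers $a$ in (\ref{window}) do not change, so the
conditions are preserved by Lemma \ref{moves}(i).

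\emph{At a crossing.} We multiply $F$ by the product of the $y_i-y_j$ over the
pairs for which $t(\delta_{ij}-\kappa)$ is a positive integer. This product is
$\Sigma_\xi$-invariant. For each of these pairs exactly one integer $a$ drops out
of (\ref{window}). For any other pair the set of integers stays the same or
grows. By Lemma \ref{moves}(i) and (ii) the conditions hold after the crossing.

\emph{At a collision.} Let $G\supset\Sigma_\xi$ be the stabiliser of $t\xi$
modulo $\Z^n$. Let $P$ be the product of the $y_i-y_j$ over the pairs for which
$t\delta_{ij}$ is a positive integer. We replace $F$ by
\begin{equation}\label{transfer}
\sum_{\sigma\in G/\Sigma_\xi}\sigma(F/P),
\end{equation}
the transfer of $F/P$ along the multijection from the multiset of the $t\xi_i$ to
its image in $\R/\Z$. To see that this lies in $L(t\xi,t\kappa)$, number the
indices so that $\xi$ is non-increasing. For a Young subgroup $G'$ put
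\[
\partial_{G'}(f)=\sum_{\sigma\in G'}\sigma\Bigl(f\Big/
\prod_{i<j,\ s_{ij}\in G'}(y_i-y_j)\Bigr).
\]
This operator is a composite of operators $\partial_{ij}$ with $s_{ij}\in G'$,
and it takes a suitable monomial in $\mathbf y$ to $1$ (cf.\ \cite{De}). If $h$
is a monomial with $\partial_{\Sigma_\xi}(h)=1$, then (\ref{transfer}) equals
$\partial_G(hF)$, and Lemma \ref{moves}(i) and (iii) apply.

Let $F$ be the element obtained after the last collision, at $t=1$. There
$G=\Sigma_\alpha$, so $F$ is $\Sigma_\alpha$-invariant. By the choice of $\kappa$
the set $I_{ij}$ then has $2d-1$ elements for a pair in one block and $2d'$
elements for any other pair. Hence $F\in x^\eta M$.

It remains to follow the exponents. At time $t$ they all have length at most
$t|\xi|$. By the strict triangle inequality, after any application of the first
rule the only possible exponent of that length is $t\xi$. It follows that just
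after a collision the exponents of that length lie in $G\cdot t\xi$, and that
only the trivial coset in (\ref{transfer}) contributes to the coefficient of
$x^{t\xi}$. That coefficient is thus divided by $P$.

A given pair takes part in $\lfloor\delta\rfloor$ such divisions and in
$\max(0,\lfloor\delta-\kappa\rfloor)$ multiplications at crossings. By the choice
of $\kappa$ we have $\lfloor\delta-\kappa\rfloor=\lfloor\delta\rfloor-d_{ij}$.
The final coefficient is therefore $g/\Pi_\xi$.
\end{proof}

\begin{proposition}\label{flat}
The modules $M_\alpha(d,d)$ and $M_\alpha(d,d-1)$, $d\ge1$, are free over $R_y$.
On $H'$ the sheaves $\cP$ and $\cP^*$ are flat over $R_y$.
\end{proposition}
\begin{proof}
The lengths of the elements of $\eta+\Z^n$ form an increasing sequence, and we
filter $x^\eta M$ by the maximal length of an exponent. By Lemmas \ref{upper} and
\ref{lower}, each successive quotient is the sum of the
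$\Pi_\xi^{-1}\Z[\mathbf y]^{\Sigma_\xi}$, with $\xi$ running over representatives
of the $\Sigma_\alpha$-orbits of the given length. These are free over $R_y$, and
hence so is $M$.

Let $\cF$ be $\cP$ or $\cP^*$. As $\cO(1)$ is ample, $H'$ is covered by affine
open sets on which the sections of $\cF$ form a direct limit of modules
$\Gamma(H',\cF(d))$. These modules are free over $R_y$ by Proposition
\ref{sections} and the first part.
\end{proof}

\section{$\Sch$-modules}

We can now extend (\ref{zero}) across every prime.

\begin{proposition}\label{purity}
$\cP$ is locally free on $H$, and $\Ext^j(\cP,\cP)=0$ for $j>0$.
\end{proposition}
\begin{proof}
We use induction on $n$. The case $n=1$ is trivial, so let $n\ge2$. Let
$T\subset X$ be the union of the image of the locus where $\cP$ is not locally
free and of the supports of the finite $R$-modules $\Ext^j(\cP,\cP)$, $j>0$. It
is a closed set, and we assume that it is not empty.

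By (\ref{zero}), $T$ has no point of characteristic zero. By Proposition
\ref{factorisation}, the induction hypothesis and the K\"unneth formula, it lies
in the small diagonal. The group scheme of translations of $\Aff^2$ acts
compatibly on $X$ and $H$, and $\cP$ is equivariant since normalisation commutes
with smooth base change. So $T$ is stable under translations, and for some prime
$p$ it contains the whole small diagonal of $X_{\mathbf F_p}$. Let $\mathfrak q$
be the generic point of that surface. Then $\dim R_{\mathfrak q}=2n-1$, and $T$
meets $\Spec R_{\mathfrak q}$ only in its closed point.

From now on we work on $H\times_X\Spec R_{\mathfrak q}$, whose closed fibre we
denote by $Z$. We have $x_1\cdots x_n\notin\mathfrak q$. The prime
$\mathfrak q\cap R_y$ defines a curve over $\mathbf F_p$, so the localisation of
$R_y$ at it is regular of dimension $n$. Proposition \ref{flat} therefore gives
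\begin{equation}\label{depth}
\operatorname{depth}\cP_h\ge n\quad\text{and}\quad
\operatorname{depth}\cP^*_h\ge n\qquad\text{for all }h\in Z.
\end{equation}

We first treat $E:=\RHom(\cP,\cP)_{\mathfrak q}$. By (\ref{depth}) the local
cohomology sheaves of $\cP$ along $Z$ vanish in degrees less than $n$. As
$R\Gamma_{\mathfrak q}(E)=\RHom(\cP,R\underline\Gamma_Z\cP)$, we get
$H^i_{\mathfrak q}(E)=0$ for $i<n$. By Lemma \ref{geometry}(ii) and local
duality, $H^{2n-1-j}_{\mathfrak q}(E)$ is the Matlis dual of $H^j(E)$. Hence
$H^j(E)=0$ for $j\ge n$.

The $H^j(E)$ with $j>0$ have finite length, and $H^0(E)=\Sch_{\mathfrak q}$ by
Proposition \ref{sections}. For $j>0$ the triangle $H^0(E)\to E\to\tau_{>0}E$
thus gives an exact sequence
\[
H^j_{\mathfrak q}(E)\to H^j(E)\to H^{j+1}_{\mathfrak q}(\Sch_{\mathfrak q}).
\]
For $j<n$ the first term is zero. So is the last, by Proposition
\ref{algebra}(i), since $j+1\le n<2n-1$. Hence $H^j(E)=0$ for all $j>0$.

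We turn to local freeness, which holds outside $Z$. Consider the triangle
\[
\cP^*\to R\mathcal{H}om(\cP,\cO)\to\mathcal N,
\]
where the cohomology sheaves of $\mathcal N$ are the $\mathcal{E}xt^j(\cP,\cO)$,
$j>0$. Let $h\in Z$ be a generic point of the support of $\mathcal N$ and put
$e=\dim\cO_h$. Then $e\le2n-1$, with equality only if $h$ is closed in $Z$.

Suppose that $\Ext^j(\cP_h,\cO_h)\ne0$ with $j>0$. By (\ref{depth}) and the
Auslander--Buchsbaum formula, $j\le e-n$. On the other hand the local cohomology
of $\RHom(\cP_h,\cO_h)$ at $h$ vanishes in degrees less than $e$, and
$\mathcal N_h$ has cohomology of finite length. The triangle therefore embeds
$\Ext^j(\cP_h,\cO_h)$ in $H^{j+1}_h(\cP^*_h)$, and (\ref{depth}) gives $j\ge n-1$.
Consequently $j=n-1$ and $e=2n-1$.

Thus $\mathcal N$ is a single sheaf $\mathcal K$, placed in degree $n-1$ and
supported on finitely many closed points. In the exact sequence
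\[
\Ext^{n-1}(\cP,\cO)\to H^0(\mathcal K)\to H^n(\cP^*)
\]
the first term is zero, as $\cO$ is a summand of $\cP$ and $n-1>0$. The last is
zero as the fibres of $\pi$ have dimension at most $n-1$. Hence $\mathcal K=0$.
Since $H$ is regular, $\cP$ is locally free along $Z$, which contradicts
$\mathfrak q\in T$.
\end{proof}

This leads to the main theorem.

\begin{theorem}\label{main}
Let $k$ be a commutative ring. Then $\cP_k$ is a vector bundle on
$\Hilb^n(\Aff^2_k)$ without higher self-extensions, and its endomorphism algebra
is $\Sch_k=\Gamma^n_k(M_n(k[x,y]))$. The functor
\[
\RHom(\cP_k,-)\colon D(\operatorname{Qcoh}\Hilb^n(\Aff^2_k))\to
D(\operatorname{Mod}\Sch_k)
\]
is an equivalence. If $k$ is Noetherian, it restricts to an equivalence between
the bounded derived categories of coherent sheaves and of finitely generated
modules.
\end{theorem}
\begin{proof}
We have $\RHom(\cP,\cP)=\Sch$ by Propositions \ref{sections} and \ref{purity}. As
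$H$ and $\Sch$ are flat over $\Z$, base change gives
$\RHom(\cP_k,\cP_k)=\Sch_k$.

We next show that on $H$ every $\cO(d)$, $d\in\Z$, lies in the thick subcategory
generated by $\cP$. By Proposition \ref{algebra}(ii), $\RHom(\cP,\cO(d))$ is a
perfect complex of $\Sch$-modules. The counit of adjunction thus gives a triangle
$\cF\to\cO(d)\to\cG$ with $\cF$ in that subcategory and $\RHom(\cP,\cG)=0$. Then
$\RHom(\cF,\cG)=0$, so $\RHom(\cG,\cF)=0$ by Lemma \ref{geometry}(ii), and
$\cO(d)\cong\cF\oplus\cG$. Now $\cO(d)$ is indecomposable, and
$\Hom(\cO,\cO(d))\ne0$ since $\pi$ is birational and $X$ is affine. As $\cO$ is a
summand of $\cP$, this forces $\cG=0$.

The same containment then holds on $H_k$. Since $\cO(1)$ is ample, $\cP_k$ is a
compact generator, and the equivalence follows by derived Morita theory (cf.\
\cite{Ke}).

Let $k$ be Noetherian. As $\pi$ is proper, the functor takes bounded coherent
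complexes to bounded complexes with finitely generated cohomology. Its inverse
$-\otimes^L_{\Sch_k}\cP_k$ takes a finitely generated module to a complex with
coherent cohomology. That complex is bounded, because $\cP_k$ is flat over $k$
and so, by the bimodule resolution, has finite Tor-dimension over $\Sch_k$.
\end{proof}

If $k$ is a field, the spectrum of $(\cP_\alpha)_k$ is Cohen--Macaulay, and by
Lemma \ref{geometry}(i) it is smooth outside codimension two. It is therefore the
normalisation of $H_k$ in the function field of $(\Aff^2_k)^n/\Sigma_\alpha$. So
the Procesi sheaves can also be defined directly over $k$.

\subsection{Surfaces}

Let $S$ be a smooth connected quasi-projective surface over an algebraically
closed field $k$. Let $q\colon S^n\to S^{(n)}$ be the quotient by $\Sigma_n$ and
$\pi\colon\Hilb^n(S)\to S^{(n)}$ the Hilbert--Chow morphism. We define $\cP_S$ as
before, from the integral closure of the structure sheaf in $k(S^n)$, and put
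\[
\Sch_S:=\bigl(q_*\cO_{S^n}\otimes\End(V^{\otimes n})\bigr)^{\Sigma_n}.
\]
This is a coherent sheaf of algebras on $S^{(n)}$, and it acts on $\cP_S$.

\begin{corollary}\label{surfaces}
In any characteristic $\cP_S$ is a vector bundle, and
$R\pi_*\mathcal{H}om(\cP_S,-)$ is an equivalence
\[
D^b(\operatorname{coh}\Hilb^n(S))\simeq D^b(\operatorname{coh}\Sch_S).
\]
\end{corollary}
\begin{proof}
The functor has the left adjoint $\pi^{-1}(-)\otimes^L_{\pi^{-1}\Sch_S}\cP_S$.
Local freeness, boundedness of the adjoint and invertibility of the unit and
counit can all be checked locally on $S^{(n)}$.

Given a cycle, the Chinese remainder theorem provides a map from an affine
neighbourhood of its support to $\Aff^2_k$ which is \'etale at the points of the
support and separates them. It identifies the formal neighbourhood of the support
with that of its image. Hence it induces an \'etale map from an affine
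neighbourhood $X'$ of the cycle to $X_k$, and over $X'$ the schemes $S^n$ and
$\Hilb^n(S)$ are the pullbacks of those for the plane. The same is then true of
$\cP_S$ and $\Sch_S$. The proof of Theorem \ref{main} applies after this flat
base change, as the thick subcategory generated by the pullback of $\cP$ still
contains all the $\cO(d)$.
\end{proof}

\section{The $p$-local case}

Fewer multisets are needed when some primes are invertible. The reduction is that
of \cite[\S4]{ES}, applied to the Hecke-Mackey functor $\alpha\mapsto\cP_\alpha$.

\begin{proposition}
(i) If $k$ is a $\Z_{(p)}$-algebra, then Theorem \ref{main} remains true with
$\cP$ replaced by the sum of those $\cP_\alpha$ for which all multiplicities of
$\alpha$ are powers of $p$, and $\Sch$ by the endomorphism algebra of that sum.

(ii) If $n!$ is invertible in $k$, then it remains true with $\cP$ replaced by
$\cQ$ and $\Sch$ by $A_n\rtimes\Sigma_n$.

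(iii) If $k$ is a field of characteristic $p$ with $0<p\le n$, then
$D^b(\operatorname{coh}H_k)$ is not equivalent, as a triangulated category, to
$D^b(\operatorname{mod}A_{n,k}\rtimes\Sigma_n)$.
\end{proposition}
\begin{proof}
If $f\colon\beta\to\alpha$ has invertible degree, then $f_*f^*=\deg f$ makes
$(\cP_\alpha)_k$ a summand of $(\cP_\beta)_k$. For (i) we split each multiplicity
of $\alpha$ into powers of $p$ according to its base $p$ expansion; the degree of
the resulting multijection is prime to $p$. For (ii) we take $\beta=[1^n]$ and
note that the bimultijections from $[1^n]$ to itself are the permutations.

For (iii), the algebra $k[\Sigma_n]$ is a retract of $A_{n,k}\rtimes\Sigma_n$.
Hence $H^*(\Sigma_n,k)$ is a retract of $\Ext^*(k,k)$ over the latter algebra,
which is therefore unbounded. This cannot happen on the smooth variety $H_k$.
\end{proof}

\begin{example}
Let $k$ be a field of characteristic $p=n$. The multisets in (i) are $[1^p]$ and
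$[p]$, so the Procesi bundle has only to be supplemented by the structure sheaf.
The derived category of $\Hilb^p(\Aff^2_k)$ is that of the following data: an
equivariant $A_{p,k}$-module $M$, an $R_k$-module $N$ with trivial action, and
equivariant $R_k$-linear maps $f_*\colon M\to N$ and $f^*\colon N\to M$ such that
\[
f^*f_*=\sum_{\sigma\in\Sigma_p}\sigma,\qquad
f_*\,a\,f^*=\sum_{\sigma\in\Sigma_p}\sigma(a)\quad\text{for }a\in A_{p,k}.
\]
\end{example}

\section{The $n!$ theorem}

In this section everything is over a field $k$, which we drop from the notation.
We know that the normalisation $Y=\Spec\cQ$ of the isospectral Hilbert scheme
$(H\times_X(\Aff^2)^n)_{\mathrm{red}}$ is Cohen--Macaulay. We shall now see that
normalising was unnecessary.

For this we need one more result of Haiman, which has not been used so far. Each
function $\phi\colon\{1,\dots,l\}\to\{1,\dots,n\}$ gives a map of $A_n$-algebras
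$A_n\otimes A^{\otimes l}\to A_n$, which evaluates the $i$'th factor at
$(x_{\phi(i)},y_{\phi(i)})$. The \emph{polygraph ring} $R(n,l)$ is the image of
the resulting map to $\prod_\phi A_n$. The polygraph theorem says that $R(n,l)$
is a free $k[\mathbf y]$-module, and it holds over any ground field (cf.\
\cite[\S4, in particular \S4.12]{H1}).

\begin{proposition}\label{generated}
The map $A_n\otimes\cO_H\to\cQ$ is surjective.
\end{proposition}
\begin{proof}
Restriction to $H^\circ$ embeds $N_l:=\Gamma(H,\cQ\otimes\cB^{\otimes l})$ in
$\prod_\phi A_n$, and the image of $A_n\otimes A^{\otimes l}$ in $N_l$ is
$R(n,l)$. We claim that $R(n,l)=N_l$. The first is free and the second is
torsion-free over $k[\mathbf y]$, so it is enough to compare them at primes of
height at most one. We may thus invert all the $y_a-y_b$ except one, say
$y_1-y_2$.

By Proposition \ref{factorisation}, $Y$ is then an open subset of
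$Y_2\times(\Aff^2)^{n-2}$, where $Y_2$ is the corresponding scheme for two points.
Now $H_2$ is covered by $U$ and its analogue with $x$ and $y$ interchanged. By
(\ref{interpolation}), the parts of $Y_2$ above these are the two charts of the
blow-up of $J=(x_1-x_2,y_1-y_2)$. So $Y$ is the blow-up of $J$ in the localised
ring $A_n$.

The pullback of $\cB$ to $Y$ is the image of the evaluation map
$A\otimes\cO_Y\to\cO_Y^n$. By the Chinese remainder theorem the image of
$A\otimes A_n\to A_n^n$ consists of the tuples with $f_1-f_2\in J$, and is
isomorphic to $A_n^{n-1}\oplus J$. Accordingly the pullback of $\cB$ is
$\cO_Y^{n-1}\oplus J\cO_Y$. Since $\Gamma(Y,J^a\cO_Y)=J^a$ for all $a\ge0$, the
claim follows.

Let $\mathcal C$ be the cokernel of $A_n\otimes\cO_H\to\cQ$. By the claim, every
section of $\cQ\otimes\cB^{\otimes l}$ maps to zero in
$\mathcal C\otimes\cB^{\otimes l}$. Antisymmetrisation makes $\cO(d)$ a subbundle
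of $\cB^{\otimes dn}$, so $\mathcal C(d)\to\mathcal C\otimes\cB^{\otimes dn}$ is
injective. Hence every section of $\cQ(d)$ maps to zero in $\mathcal C(d)$. For
large $d$ these sections generate $\cQ(d)$, so $\mathcal C=0$.
\end{proof}

For an ideal $I\subset k[x,y]$ of colength $n$ we let
$\ell_I\colon A_n\to\Lambda^n(k[x,y]/I)\cong k$ be the linear form
$a_1\otimes\dots\otimes a_n\mapsto a_1\wedge\dots\wedge a_n$.

\begin{theorem}
Over any field the isospectral Hilbert scheme is normal, Gorenstein and flat of
degree $n!$ over $\Hilb^n(\Aff^2)$. For every ideal $I$ of colength $n$ the
bilinear form $(f,g)\mapsto\ell_I(fg)$ on $A_n$ has rank $n!$.
\end{theorem}
\begin{proof}
By Proposition \ref{generated} the normal variety $Y$ is a closed subscheme of
$H\times_X(\Aff^2)^n$. It is $\Sigma_n$-stable and maps onto $H$, so it is the
whole reduced fibre product. It is flat of degree $n!$ by Theorem \ref{main}.

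The description of the different in the proof of Proposition \ref{sections} shows
that, over $\Z$,
\[
(f,g)\mapsto\sum_{\sigma\in\Sigma_n}\sigma(fg/\Delta)
\]
is a perfect pairing $\cQ\otimes\cQ\to\cO(D)$ on $U\cup H^\circ$. By reflexivity
it is perfect everywhere, and it remains so over $k$. Thus the dualising sheaf of
$Y$ over $H$ is invertible, and $Y$ is Gorenstein.

Under $\cO(D)\cong\det\cB$ the pairing of $a_1\otimes\dots\otimes a_n$ with $1$ is
$a_1\wedge\dots\wedge a_n$, as one sees on $H^\circ$. So $\ell_I(fg)$ is the
pullback of a non-degenerate form along the surjection from $A_n$ to the fibre of
$\cQ$ at $I$, and that fibre has dimension $n!$.
\end{proof}

If $I$ is a monomial ideal and $x^{a_j}y^{b_j}$ are the monomials outside it, then
$\ell_I$ is the Garsia--Haiman determinant $\det(x_i^{(a_j)}y_i^{(b_j)})$ in the
divided power algebra dual to $A_n$. The theorem then says that its partial
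derivatives of all orders span a space of dimension $n!$ in every characteristic.

\end{document}
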